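\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\et}{\text{\'et}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rationally connected fourfolds]{The integral Tate conjecture for rationally connected fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Tate conjecture for divisors on surfaces is equivalent to the integral Tate conjecture, at all primes $\ell\neq p$, for separably rationally connected fourfolds over $\Fb$. The main step is unconditional: on such a fourfold, an integral class of degree $4$ with an algebraic multiple comes from a curve class with the same property on another smooth projective variety.
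\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\Fb$ and let $\ell\neq p$ be a prime. Choose a model of $X$ over a finite field. A cohomology class is a \emph{Tate class} if an open subgroup of the Galois group of that field fixes it. The integral Tate conjecture for $X$ asks that the map
\begin{equation}\label{iTate}
CH^i(X)\otimes\Z_\ell\to\{\text{Tate classes in }H^{2i}_{\et}(X,\Z_\ell(i))\}
\end{equation}
be onto. We write $(T_p)$ for the Tate conjecture for divisors on all smooth projective surfaces over finite fields of characteristic $p$.

Under $(T_p)$, the map (\ref{iTate}) is onto for divisors, and Schoen \cite{Sch98} proved that it is onto for $1$-cycles. This settles dimension at most $3$. In codimension $2$ there are counterexamples. Torsion ones go back to Atiyah and Hirzebruch \cite{AH62,CTSz10}. Pirutka and Yagita \cite{PY} found counterexamples modulo torsion for $\ell=2,3,5$, Kameko \cite{Kam} and Antieau \cite{Ant} treated all $\ell$, and Benoist \cite{Ben} lowered the dimension. In the other direction, Charles and Pirutka \cite{CP} proved the conjecture for cubic fourfolds when $p\geq5$. For $1$-cycles on separably rationally connected varieties, Tian and Xu \cite{TX} recently proved it without assuming $(T_p)$; see also \cite{SS} for related results on unramified cohomology.

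The first case beyond Schoen's theorem is that of $2$-cycles on a fourfold. We treat it for the following class of varieties, which includes the reduction modulo almost all primes of any smooth Fano fourfold over a number field. A smooth connected projective variety is \emph{of type} (RC) if it is separably rationally connected, or if it has a morphism onto a smooth curve whose general fibre is smooth and separably rationally connected.

\begin{thm}\label{main}
The following statements are equivalent:
\begin{itemize}
\item[(i)] the conjecture $(T_p)$ holds;
\item[(ii)] for every fourfold $X$ of type {\rm(RC)} over $\Fb$, every prime $\ell\neq p$ and every $i$, the map {\rm(\ref{iTate})} is onto.
\end{itemize}
They imply that $H^3_{nr}(X,\Q_\ell/\Z_\ell(2))=0$ for all such $X$ and $\ell$.
\end{thm}

The analogue of (ii) over $\mathbb C$ is false: Schreieder \cite{Schr} constructed unirational fourfolds for which the integral Hodge conjecture fails at the prime $2$. There is a similar contrast for threefolds. Voisin \cite{Voi15} found unirational complex threefolds with trivial Artin--Mumford invariant and no cohomological decomposition of the diagonal; see \cite{ACV} for very general varieties in characteristic $p$. Over $\Fb$ we obtain the following statement, which was known for cubic threefolds \cite{Mbo}.

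\begin{cor}\label{three}
Assume $(T_p)$. Let $Y$ be a smooth projective separably rationally connected threefold over $\Fb$, let $y$ be a point of $Y$ and let $\ell\neq p$. Then $H^3_{\et}(Y,\Z_\ell)$ is torsion free if and only if
$$[\Delta_Y]=[Y\times y]+[Z]\quad\text{in }H^6_{\et}(Y\times Y,\Z_\ell(3))$$
for a $\Z_\ell$-cycle $Z$ supported on $D\times Y$, where $D\subset Y$ is a divisor.
\end{cor}

Both results follow from Schoen's theorem and from the next statement, which depends on no conjecture. For $V$ smooth and projective over an algebraically closed field, put
$$\Cok^i(V)=\operatorname{coker}\big(CH^i(V)\otimes\Z_\ell\to H^{2i}_{\et}(V,\Z_\ell(i))\big)$$
and $\Cok_1(V)=\Cok^{\dim V-1}(V)$.

\begin{thm}\label{reduction}
Let $k$ be an algebraically closed field, $\ell$ a prime invertible in $k$, and $X$ a fourfold of type {\rm(RC)} over $k$. If $\ell=2$, assume that
\begin{equation}\label{star}
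H^6_{\et}(X,\Z/2)\text{ is generated by classes of curves.}
\end{equation}
Then there are a smooth projective variety $V$ and a cycle $\Gamma\in CH^3(V\times X)$ such that
$$\Gamma_*:\Cok_1(V)_{tors}\to\Cok^2(X)_{tors}$$
is onto.
\end{thm}

For $X$ separably rationally connected, condition (\ref{star}) always holds by \cite[Theorem 1.6]{TX}.

In section \ref{Motives} we use the Bloch--Kato conjecture to express a torsion element of $\Cok^2(X)$ as a motivic family of $1$-cycles on $X$. In section \ref{Bundles} we realize the parameter space as a singular affine scheme $S$, and the family as a characteristic class of bundles on $X\times S$. For odd $\ell$ this is the third Chern class. For $\ell=2$ we need half of it, which hermitian $K$-theory provides. In section \ref{Smooth} we move this class to a family of smooth curves, and we attach rational curves in order to replace $S$ by a smooth variety.

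Attaching rational curves to remove obstructions is the technique of Koll\'ar--Miyaoka--Mori and Graber--Harris--Starr \cite{Kol,GHS}. Voisin \cite{Voi22} and Koll\'ar--Tian \cite{KT} used it for families of $1$-cycles over singular curves, and our last step extends their idea to a base of higher dimension. Obtaining smooth cycles from bundles is an old idea of Hironaka and Kleiman. The map from motivic spheres to hermitian $K$-theory was studied by Asok and Fasel \cite{AF}.

\section{Non algebraic classes as maps of motives}\label{Motives}

\subsection{Conventions}
From now on $k$ is algebraically closed, $\ell$ is invertible in $k$, and $X$ is a smooth connected projective fourfold over $k$. Let $SH$ be the stable motivic homotopy category of $k$, localized at $\ell$, with unit $\one$ and spheres $S^{a,b}$. Let $DM$ be the category of motives with $\Z_{(\ell)}$-coefficients and $M:SH\to DM$ the motive functor. For $A\in SH$ and $N\in DM$ we put $[A,N]=\operatorname{Hom}(M(A),N)$ and $H^{a,b}(A)=[A,\Z_{(\ell)}(b)[a]]$. For a scheme $S$, the symbols $M(S)$ and $H^{a,b}(S)$ refer to $S_+$. We denote $\ell$-adic completion by $(-)^\wedge$.

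We use the following results.
\begin{itemize}
\item[(F1)] (Morel \cite{Mor}.) Let $F$ be the function field of a variety over $k$. The stable group $[\operatorname{Spec}F_+\wedge S^{a,b},S^{c,d}]$ is zero if $a-b<c-d$. If $a-b=c-d$ it is, before localization, $K^{MW}_{d-b}(F)$. Every stable map $\operatorname{Spec}F_+\wedge S^{3,0}\to S^{6,3}$ comes from an unstable one. For $j=-1,0,1,2$ the group $K_j^{MW}(k)$ is $\Z/2\cdot\eta$, $\Z$, $k^*$, $K_2(k)$ respectively, and $K_2(k)$ is uniquely divisible.
\item[(F2)] (Rost--Voevodsky \cite{Voe}.) On a smooth variety, $\Z/\ell^n(q)\simeq\tau_{\leq q}R\epsilon_*\mu_{\ell^n}^{\otimes q}$, where $\epsilon$ is the projection from the \'etale site to the Zariski site. We put $\cH^q=R^q\epsilon_*\mu_{\ell^n}^{\otimes q}$. This sheaf is zero when $q$ exceeds the dimension.
\item[(F3)] (\cite{Le14}, \cite[\S2]{RSO}.) Let $f_q\one$ be the slice tower of $\one$, with layers $s_q\one$. Then $s_0\one=H\Z_{(\ell)}$ and $s_1\one=\Sigma^{1,1}H(\Z_{(\ell)}/2)$. Each $s_q\one$ is a finite sum of spectra $\Sigma^{a,q}HA$, with $A$ a finitely generated $\Z_{(\ell)}$-module.
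\item[(F4)] (Levine \cite[Theorem 7.3]{Le13}; see also \cite[\S5]{BEO}.) On a given smooth variety $U$, the homotopy sheaves of $f_q\one$ in a given bidegree form a pro-zero system as $q\to\infty$. By the descent spectral sequence, so do the groups $[\Sigma^{a,b}U_+,f_q\one]$.
\end{itemize}

\subsection{The spectra $T_n$}
Since $K_1^{MW}(k)=k^*$, a generator of the Tate module $T_\ell(k^*)$ lifts to a map $\tau:S^{1,0}\to(S^{1,1})^\wedge$. On motivic cohomology modulo $\ell^n$ it induces multiplication by a primitive $\ell^n$-th root of unity. We use $\tau$ to identify Tate twists in \'etale cohomology. Let $P$ be the cofibre of $\tau$ and put $T_n=P/\ell^n$ for $n\geq1$. There are cofibre sequences
\begin{equation}\label{cof}
S^{1,0}/\ell^n\xrightarrow{\tau}S^{1,1}/\ell^n\to T_n,\qquad P\to T_n\to\Sigma P.
\end{equation}
There is also a map $T_{n+1}\to T_n$ which is the identity on $P$ and multiplication by $\ell$ on $\Sigma P$.

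\begin{lemma}\label{Tn}
\begin{itemize}
\item[(i)] For $U$ smooth and $q\geq1$ we have
$$H^{j,q}(U_+\wedge T_n)=H^{j-q-3}_{Zar}(U,\cH^q).$$
\item[(ii)] If $N$ is an effective geometric motive, then $[\Sigma^jT_n,N(1)]=0$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
By (F2) the cone of $\tau:\Z/\ell^n(q-1)\to\Z/\ell^n(q)$ is $\cH^q[-q]$. With (\ref{cof}) this gives (i). Motives of smooth projective varieties generate the effective geometric motives as a thick subcategory \cite{Bon}. So in (ii) we may take $N=M(V)$ with $V$ smooth projective of dimension $e$. By duality the groups in question are $H^{*,e+1}(V_+\wedge T_n)$, and these vanish by (i).
\end{proof}

Put $R=M(X)(-1)[-2]$. By duality $[A,R]=H^{6,3}(X_+\wedge A)$. In particular, for $V$ smooth, a map $M(V)\to R$ is an element of $CH^3(V\times X)\otimes\Z_{(\ell)}$.

For $N\in DM$ put $D(N)=[P,N^\wedge]$. As $[T_n,N]=[T_n,N^\wedge]$, restriction to $P$ gives a surjection
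\begin{equation}\label{surj}
[T_n,N]\twoheadrightarrow D(N)[\ell^n].
\end{equation}
It is natural in $N$ and compatible with the maps $T_{n+1}\to T_n$.

\begin{lemma}\label{D}
For $V$ smooth and projective, $D(M(V))=\Cok_1(V)$. The group $D(R)$ is a subgroup of $\Cok^2(X)$ containing all the torsion. These identifications are compatible with correspondences $M(V)\to R$.
\end{lemma}
\begin{proof}
Consider the exact sequence
$$[S^{2,1},N^\wedge]\xrightarrow{\tau}[S^{2,0},N^\wedge]\to D(N)\to[S^{1,1},N^\wedge].$$
Take $(W,i)=(V,\dim V-1)$ if $N=M(V)$, and $(W,i)=(X,2)$ if $N=R$. In terms of completed motivic cohomology the sequence reads
$$H^{2i,i}(W,\Z_\ell)\to H^{2i,i+1}(W,\Z_\ell)\to D(N)\to H^{2i+1,i}(W,\Z_\ell)=0.$$
The first group is the derived completion of $CH^i(W)$. Its image in \'etale cohomology is the $\Z_\ell$-span of the cycle classes.

For $W=V$ the second group equals $H^{2i}_{\et}(V,\Z_\ell)$ by (F2). For $W=X$, consider the cone of the map from completed motivic cohomology of weight $3$ to \'etale cohomology. It is complete, and modulo $\ell$ it lies in degrees $\geq4$ by (F2). Hence its $H^3$ is zero and its $H^4$ is torsion free. So $H^{4,3}(X,\Z_\ell)$ injects into $H^4_{\et}(X,\Z_\ell)$ with torsion free cokernel. The last assertion holds because the comparison with \'etale cohomology commutes with correspondences.
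\end{proof}

\subsection{Lifting to the sphere spectrum}

\begin{lemma}\label{slices}
For all $j$ we have $[S^{j,0},T_n]=0$ and $[X_+\wedge T_n,\Sigma^{j,3}f_2\one]=0$.
\end{lemma}
\begin{proof}
The map $\tau:H^{*,q}(k,\Z/\ell^n)\to H^{*,q+1}(k,\Z/\ell^n)$ is bijective for $q\geq0$. By (F3), the groups $[S^{j,0},T_n\wedge s_q\one]$ therefore vanish for all $j$ and all $q\geq0$. So the tower $[S^{j,0},T_n\wedge f_q\one]$, $q\geq0$, is constant, and by (F4) it is zero. In the same way, Lemma \ref{Tn}(i) shows that $[X_+\wedge T_n,\Sigma^{j,3}s_q\one]=0$ when $q+3>4$, and (F4) gives the second assertion.
\end{proof}

\begin{prop}\label{lift}
Let $\alpha\in\Cok^2(X)_{tors}$. If $\ell=2$, assume {\rm(\ref{star})}. For some $n$ there is a stable map $w:X_+\wedge T_n\to S^{6,3}$ whose class $u\in H^{6,3}(X_+\wedge T_n)=[T_n,R]$ is sent to $\alpha$ by {\rm(\ref{surj})}.
\end{prop}
\begin{proof}
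By Lemma \ref{D}, the element $\alpha$ is the image of some $u\in[T_n,R]$. The obstruction to lifting $u$ along $\one\to s_0\one$ lies in $[X_+\wedge T_n,\Sigma^{7,3}f_1\one]$. By Lemma \ref{slices} and (F3), this group is zero if $\ell$ is odd, and is $H^{8,4}(X_+\wedge T_n,\Z/2)$ if $\ell=2$.

Let $\ell=2$. The exact sequence
$$CH^3(X)/2\to H^6_{\et}(X,\Z/2)\to H^{8,4}(X_+\wedge P,\Z/2)\to H^{7,3}(X,\Z/2)=0$$
and (\ref{star}) show that the obstruction vanishes on $X_+\wedge P$. Thus it comes from $X_+\wedge\Sigma P$. As it is killed by $2$ there, it vanishes after composition with $T_{n+1}\to T_n$. This composition does not change $\alpha$.
\end{proof}

\section{Bundles on a singular parameter space}\label{Bundles}

\subsection{A scheme approximating $T_n$}
A \emph{stratified scheme} is a reduced quasi-projective $k$-scheme $S$ covered by finitely many smooth irreducible closed subvarieties, the \emph{strata}, such that the intersection of two strata is, as a set, a union of strata. We view $S$ as a motivic space, through the sheaf that it represents on smooth schemes. A map from a smooth connected scheme to $S$ factors through a stratum. So if $S$ is the union of two unions of strata $S'$ and $S''$, it is their homotopy pushout along $(S'\cap S'')_{red}$. This gives Mayer--Vietoris sequences, which allow induction on the number of strata.

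\begin{lemma}\label{open}
If an open subset $S^\circ\subset S$ meets every stratum, then $[T_n,M(S^\circ)]\to[T_n,M(S)]$ is bijective.
\end{lemma}
\begin{proof}
By Mayer--Vietoris and the Gysin triangles, the cone of $M(S^\circ)\to M(S)$ is an iterated extension of shifts of motives $M(Z)(c)$, with $Z$ smooth and $c\geq1$. Apply Lemma \ref{Tn}(ii).
\end{proof}

\begin{prop}\label{S}
There are a pointed connected affine stratified scheme $S$, a stable map $\rho:\Sigma^\infty S\to T_n$ and an unstable map $c:S\to S^{3,0}$ such that:
\begin{itemize}
\item[(i)] $M(\rho)$ has a section, and its cone is $\Z_{(\ell)}(2)[4]$;
\item[(ii)] the fibre of $\Sigma^\infty c$ is an iterated extension of spheres $S^{a,b}$ with $a-b\leq2$.
\end{itemize}
\end{prop}
\begin{proof}
Put $m=\ell^n$ and $G=SL_2/\mu_m$, with $\mu_m$ in the diagonal torus. Up to $\bA^1$-equivalence, $G$ is the complement of the zero section in a line bundle of degree $\pm m$ on $\bP^1$. Hence $\Sigma^\infty G$ is the fibre of the map from $\bP^1=S^{2,1}$ to the Thom spectrum of this bundle. The Thom spectrum has cells $S^{2,1}$ and $S^{4,2}$, and by (F1) the attaching map is $0$ or $\eta$. If $\ell$ is odd, then $\eta=0$ in $SH$. If $\ell=2$, then $Sq^2$ kills the Thom class because $m$ is even, whereas $Sq^2$ detects $\eta$. So the Thom spectrum is $S^{2,1}\vee S^{4,2}$. By (F1) the map from $\bP^1$ is $(\pm m,0)$, and we get
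$$\Sigma^\infty G\simeq S^{1,1}/m\ \vee\ S^{3,2}.$$

The simplicial group $SL_2(k[\Delta^\bullet])$ is connected, with fundamental group $K_2^{MW}(k)$ \cite{AHW,Mor}. Its quotient by $\mu_m$ is a Kan complex. The fundamental group of this quotient is an extension of $\mu_m$ by a uniquely divisible group, so the extension splits. Let $K$ be an ordered triangulation of the Moore space $S^1\cup_me^2$. A splitting gives a simplicial map from $K$ to the quotient, and hence a morphism $|K|\to G$. Here $|K|\subset\bA^r$ is the union of the affine simplices indexed by $K$; as a motivic space it is equivalent to $K$. By construction, the torsor $SL_2\to G$ pulls back to the universal cover of $K$. Thus $H^{1,1}(G,\Z/\ell)\to H^{1,1}(K,\Z/\ell)$ is non zero.

Embed $|K|$ in $G\times\bA^r$ as a graph. Let $CK$ be the cone on $K$, and let $S$ be the affine scheme obtained by gluing $G\times\bA^r$ and $|CK|$ along $|K|$. Its strata are $G\times\bA^r$ and the simplices. As a motivic space, $S$ is the cofibre of $K\to G$. Let $c$ be the composite $S\to\Sigma K\to S^{3,0}$ collapsing onto the top cell. The other cells are $S^{1,1}$, $S^{2,1}$, $S^{3,2}$ and $S^{2,0}$, which gives (ii).

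By Lemma \ref{slices} we have $[\Sigma^\infty K,T_n]=0$. So the composite $\Sigma^\infty K\to\Sigma^\infty G\to S^{1,1}/m$ equals $\tau\circ\theta$ for some $\theta:\Sigma^\infty K\to S^{1,0}/m$. Let $\rho$ be the induced map of cofibres. The map $M(\theta)$ is an endomorphism of $\Z/m[1]$. It is non zero on $H^{1,1}(-,\Z/\ell)$, so it is invertible. Hence the cone of $M(\rho)$ is $M(S^{3,2})[1]=\Z_{(\ell)}(2)[4]$. By Lemma \ref{Tn}(ii) the map from $M(T_n)$ to this cone is zero, so $M(\rho)$ has a section.
\end{proof}

\subsection{Characteristic classes}
Let $E$ be the algebraic $K$-theory spectrum $KGL$ if $\ell$ is odd, and the hermitian $K$-theory spectrum $KQ$ if $\ell=2$. We do not localize $E$. Put $\mathbf E=\Omega^\infty\Sigma^{6,3}E$, and let $\iota:S^{6,3}\to\mathbf E$ be induced by the unit.

\begin{lemma}\label{sigma}
There is a reduced class $\sigma\in H^{6,3}(\mathbf E)$ such that $\iota^*\sigma$ is the canonical generator of the reduced cohomology of $S^{6,3}$.
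\end{lemma}
\begin{proof}
For $KGL$ we have $\mathbf E=\Z\times BGL$, and $\iota$ is the third power of the Bott class. Its Chern class $c_3$ is $\pm2$ times the generator. So for odd $\ell$ we take $\sigma=\pm c_3/2$.

For $KQ$ we have $\mathbf E\simeq O/GL$ \cite[Theorem 1.3]{ST}. The neutral component of $O_{2r}/GL_r$ is an affine bundle over a Grassmannian of maximal isotropic subspaces. For large $r$ its Chow groups of codimension $1,2,3$ have bases $e_1$; $e_1^2$; and $e_1^3,e_3$. Here $2e_i$ is, up to sign, the $i$-th Chern class of the tautological bundle \cite[\S86]{EKM}. The classes $e_3$ are compatible as $r$ grows, so they come from a class on $O/GL$.

By compactness $\iota$ factors through some $O_{2r}/GL_r$. Let $\xi$ be the $K_0$-class on it given by the forgetful map $KQ\to KGL$. The Wu formula $c_3\equiv Sq^2c_2+c_1c_2\pmod 2$ shows that $c_3(\xi)=2ae_3+be_1^3$ with $a,b\in\Z$. Now $\iota^*\xi$ is the third power of the Bott class, and $\iota^*e_1=0$. Therefore $\pm2=2a\,\iota^*e_3$, and we take $\sigma=\pm e_3$.
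\end{proof}

\begin{lemma}\label{bundles}
Let $W$ be a connected stratified scheme. Every class of $\ell$-power order in $E^{6,3}(W)$ is the pullback of a class in $E^{6,3}(U)$ under a morphism of schemes $W\to U$, with $U$ smooth and quasi-projective.
\end{lemma}
\begin{proof}
Let $F(W)$ be the non connective $K$-theory spectrum of the scheme $W$ if $\ell$ is odd. If $\ell=2$, let it be the Karoubi--Grothendieck--Witt spectrum $\mathbb GW^{[3]}(W)$ of \cite{Sch17}. There is a natural map
$$F(W)\to\operatorname{Map}(\Sigma^\infty W_+,\Sigma^{6,3}E),$$
which is an equivalence for smooth $W$.

Modulo $\ell$, $K$-theory is invariant under nilpotent thickenings and satisfies Mayer--Vietoris for closed covers \cite{Wei}. So does $\mathbb GW^{[3]}/2$. Indeed, on quasi-projective $k$-schemes it is the spectrum of homotopy fixed points of the duality on $K$-theory modulo $2$ (\cite[\S2]{BKSO}, \cite[\S8]{Sch17}). By induction on the strata, our map is an equivalence modulo $\ell$. Its cofibre has uniquely $\ell$-divisible homotopy groups, so a class of $\ell$-power order lifts to $\pi_0F(W)$.

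The group $K_0(W)$ is generated by vector bundles. The group $GW^{[3]}_0(W)$ is $\pi_0$ of the fibre of the hyperbolic map $K(W)\to GW(W)$ \cite[Theorem 6.1]{Sch17}. It is generated by the classes of formations \cite[\S4]{Sch10}; a formation is a bundle with a non degenerate symmetric form and two Lagrangian subbundles. These classes commute with pullback.

A vector bundle on $W$ becomes globally generated after a twist, so it is pulled back from the product of a Grassmannian and a projective space. Over this product, non degenerate symmetric forms with two Lagrangians are parametrized by a smooth quasi-projective scheme. So each generator is pulled back from a smooth quasi-projective variety. For a linear combination of generators, take the product of these varieties.
\end{proof}

\begin{prop}\label{pullback}
Let $u$ be as in Proposition \ref{lift}, and $S,\rho$ as in Proposition \ref{S}. There are a smooth quasi-projective variety $U$, a morphism $\varphi:X\times S\to U$ and a class $\gamma\in CH^3(U)\otimes\Z_{(\ell)}$ such that $\rho^*u=\varphi^*\gamma$ in $H^{6,3}(X\times S)$.
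\end{prop}
\begin{proof}
The identity of $T_n$ has $\ell$-power order. So $w$ and $\rho$ are also maps in the non localized stable category, and $w\circ\rho$ has $\ell$-power order. Composing with the unit of $E$, we get a map $w':X_+\wedge S\to\mathbf E$. By Lemma \ref{bundles} the class $w'^*\sigma$ has the form $\varphi^*\gamma$. It remains to prove that $w'^*\sigma=\rho^*u$.

We first check this over $F=k(X)$. By Proposition \ref{S}(ii) and (F1), the restriction of $w\circ\rho$ to $\operatorname{Spec}F_+\wedge S$ is $w_0\circ c$, for an unstable map $w_0:\operatorname{Spec}F_+\wedge S^{3,0}\to S^{6,3}$. Then $w'$ restricts to $\iota\circ w_0\circ c$. By Lemma \ref{sigma}, both classes restrict to the pullback of the generator under $w_0\circ c$.

For any open subset $X^\circ\subset X$ we have $H^{3,1}(X^\circ)=0$. So Proposition \ref{S}(i) and Lemma \ref{Tn}(i) give
$$H^{6,3}(X^\circ_+\wedge S)=H^{6,3}(X^\circ_+\wedge T_n)=H^0(X^\circ,\cH^3).$$
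By the Bloch--Ogus theorem, a section of $\cH^3$ is determined by its value at the generic point.
\end{proof}

\section{Smoothing the parameter space}\label{Smooth}

So far $X$ has been any fourfold, subject to (\ref{star}) if $\ell=2$. Rational connectedness enters in the next statement.

\begin{prop}\label{smoothing}
Let $X$ be of type {\rm(RC)} and let $S$ be an affine stratified scheme. Let $\varphi:X\times S\to U$ be a morphism to a smooth quasi-projective variety, let $\gamma\in CH^3(U)\otimes\Z_{(\ell)}$, and let $g:M(S)\to R$ be the map given by $\varphi^*\gamma$. Then, for every $v\in[T_n,M(S)]$, the composite $g\circ v$ factors through the motive of a smooth projective scheme.
\end{prop}

We first deduce the results of the introduction.

\begin{proof}[Proof of theorem \ref{reduction}]
Let $\alpha\in\Cok^2(X)_{tors}$. Take $u$ from Proposition \ref{lift}, and let $v\in[T_n,M(S)]$ be given by a section of $M(\rho)$. Then $u=(\rho^*u)\circ v$. By Propositions \ref{pullback} and \ref{smoothing}, $u$ factors as
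$$M(T_n)\xrightarrow{u'}M(V)\xrightarrow{\Gamma}R$$
with $V$ smooth and projective. By (\ref{surj}) and Lemma \ref{D}, the map $u'$ defines a torsion element of $\Cok_1(V)$ whose image under $\Gamma$ is $\alpha$.

The group $\Cok^2(X)_{tors}$ is finite, so finitely many pairs $(V,\Gamma)$ with $V$ connected suffice. Take the product of these varieties and the sum of the pulled back cycles, and clear denominators, which are prime to $\ell$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Assume $(T_p)$. Then the Tate conjecture for divisors holds in every dimension \cite[Theorem 4.3]{Morr}, and it holds integrally by the Kummer sequence. With Schoen's theorem, this leaves only $i=2$.

The group $CH_0(X)$ is supported on a curve, over any algebraically closed extension of $\Fb$. By \cite{BS}, a multiple of the diagonal is rationally equivalent to the sum of a cycle on $D\times X$ and a cycle on $X\times C$, for a divisor $D$ and a curve $C$. Let $\tilde D$ be a smooth projective alteration of $D$. Letting this decomposition act on cohomology, we see that $H^2_{\et}(X,\Q_\ell(1))$ is algebraic. We also see that every Tate class in $H^4_{\et}(X,\Q_\ell(2))$ is the image of a Tate class in $H^2_{\et}(\tilde D,\Q_\ell(1))$, and so is algebraic. Thus it suffices to show that $\Cok^2(X)$ is torsion free.

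We check (\ref{star}) when $\ell=2$. By hard Lefschetz, all of $H^6_{\et}(X,\Z_2(3))$ consists of Tate classes, and these are algebraic by Schoen's theorem. Smooth projective separably rationally connected varieties are simply connected \cite{Deb}, and fibrations in such varieties over a curve have sections \cite{dJS}. So the fundamental group of $X$ is that of a point or of a curve, and $H^7_{\et}(X,\Z_2)$ is torsion free. Hence every class in $H^6_{\et}(X,\Z/2)$ lifts to $\Z_2$-coefficients, and (\ref{star}) follows.

Let $V$ be as in Theorem \ref{reduction}. A class with an algebraic multiple is a Tate class, because the torsion in cohomology is finite. So Schoen's theorem gives $\Cok_1(V)_{tors}=0$, and therefore $\Cok^2(X)_{tors}=0$. This proves (ii). By \cite[Th\'eor\`eme 2.2]{CTK}, the group $H^3_{nr}(X,\Q_\ell/\Z_\ell(2))$ is then divisible. The decomposition of the diagonal shows that it has finite exponent, so it is zero.

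Conversely, assume (ii). A smooth projective surface over $\Fb$ is birational to a surface in $\bP^4$. By embedded resolution \cite{CJS}, it is birational to a smooth surface $Y$ in a smooth projective rational fourfold. Let $X$ be the blow-up of this fourfold along $Y$. Algebraic correspondences make $H^2_{\et}(Y,\Q_\ell(1))$ a direct summand of $H^4_{\et}(X,\Q_\ell(2))$. So all Tate classes of degree $2$ on $Y$ are algebraic. This property is birationally invariant, and taking traces gives $(T_p)$.
\end{proof}

\begin{proof}[Proof of corollary \ref{three}]
If the decomposition exists, every class in $H^2_{\et}(Y,\mu_{\ell^n})$ is supported on a divisor. Then $Br(Y)$ has no $\ell$-torsion, and $H^3_{\et}(Y,\Z_\ell)$ is torsion free.

Suppose that $H=H^3_{\et}(Y,\Z_\ell(1))$ is torsion free. Since $Y$ is simply connected, duality shows that all its cohomology is torsion free and that $H^1=H^5=0$. As in the previous proof, $H^2$ and $H^4$ are algebraic. So we only need to treat the K\"unneth component $\delta\in H^3\otimes H^3$ of the diagonal.

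All maps below are equivariant for an open subgroup of the Galois group. By \cite{BS}, $H\otimes\Q_\ell$ is a direct summand of $H^1_{\et}(A,\Q_\ell)$ for an abelian variety $A$. Changing $A$ by an isogeny, we make $H$ a direct summand of $H^1_{\et}(A,\Z_\ell)$. The identity of this last group is a Tate class of dimension one on $A\times\hat A$. By Schoen's theorem it factors through $H^1_{\et}(C,\Z_\ell)$, for a smooth projective, possibly disconnected, curve $C$. So the identity of $H$ factors as $H\to H^1_{\et}(C,\Z_\ell)\to H$. Both maps are Tate classes in $H^4_{\et}(Y\times C,\Z_\ell(2))$. By Theorem \ref{main} they are classes of $2$-cycles. A $2$-cycle on $Y\times C$ lies over a divisor $D$ of $Y$, so their composite $\delta$ is the class of a cycle on $D\times Y$.
\end{proof}

\begin{proof}[Proof of proposition \ref{smoothing}]
There are four steps. The first sets up the formalism. We then reduce to a family of smooth curves, and next to a family of connected smooth curves through a fixed point. In the last step we attach rational curves.

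\medskip
\emph{Step 1: good classes.}
Let $S$ be any stratified scheme. Call $g\in H^{6,3}(X\times S)$ \emph{good} if it satisfies the conclusion of the proposition. Good classes form a $\Z_{(\ell)}$-module, and they are stable under pullback along morphisms $S'\to S$. We need two more properties.
\begin{itemize}
\item[(a)] If $[T_n,M(S')]\to[T_n,M(S)]$ is onto and the pullback of $g$ to $S'$ is good, then $g$ is good.
\item[(b)] If $S$ is smooth, every class is good.
\end{itemize}
Property (a) is clear. For (b), we may assume that $S$ is connected, and by (a) and Lemma \ref{open} we may shrink it. By Gabber's theorem \cite[Expos\'e X]{ILO}, we may then assume that there is a finite surjection $S'\to S$ of degree prime to $\ell$, with $S'$ open in a smooth projective variety $V$. The transfer splits $M(S')\to M(S)$. The pullback of $g$ lies in $CH^3(X\times S')\otimes\Z_{(\ell)}$, so it extends to $X\times V$. Now apply (a).

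Let $\cC\to S$ be a flat projective family of curves with a morphism $\cC\to X$. We attach to it a class $\langle\cC\rangle\in H^{6,3}(X\times S)$. Let $W\subset X\times S$ be a closed subset which contains the image of $\cC$ and has fibres of dimension $\leq1$ over $S$. For a stratum $S_i$, the group with supports $H^{j,3}_W(X\times S_i)$ is zero for $j<6$. For $j=6$ it is the group of codimension $3$ cycles supported in $W$. By Mayer--Vietoris, $H^{6,3}_W(X\times S)$ is the group of systems of such cycles that are compatible under restriction to smaller strata. By flatness, the pushforwards of the cycles $[\cC\times_SS_i]$ form such a system. It defines $\langle\cC\rangle$. This class commutes with base change, and a relation between cycles which holds on each stratum gives the same relation between classes.

Now let $S$ be as in the proposition. Fix a finite set $\Sigma\subset S(k)$ meeting every stratum. By (a) and Lemma \ref{open} we may replace $S$ by any affine open neighbourhood of $\Sigma$. We call this \emph{shrinking} $S$.

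\medskip
\emph{Step 2: reduction to a family of smooth curves.}
Replacing $U$ by its product with $X$ and an affine space, we make $\varphi$ a closed immersion. Put $Y=\varphi(X\times\Sigma)$. Consider projective morphisms $f:Z\to U$ with $Z$ integral of dimension $\dim U-3$. Let $B(f)$ be the closed set of points of $f^{-1}(Y)$ at which $Z$ is singular or $f$ is not transversal to $Y$. We claim that \emph{the classes $f_*[Z]$ with $B(f)=\emptyset$ generate $CH^3(U)$}. The proof is a variant of Chow's moving lemma. It suffices to write $f_*[Z]$, when $b=\dim B(f)\geq0$, as a combination of such classes with smaller $b$.

Normalization does not increase $b$, so let $Z$ be normal. Extend $f$ to a morphism $\bar Z\to\bar U$ of projective compactifications, with $\bar Z$ normal. Embed $\bar Z$ in $\bar U\times\bP^r$ and replace $(U,Y)$ by $(U\times\bP^r,Y\times\bP^r)$. This does not change the sets $B(\cdot)$, and we push the result forward at the end. So we may assume that $\bar Z\subset\bar U$. Putting $e=\dim U$, we have $\dim Z+\dim Y=e+1$.

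Let $\pi=(s_0:\dots:s_e):\bar U\to\bP^e$ be given by general sections of a high power of an ample bundle. It is finite, flat on $U$, and \'etale at the generic point of $Z$. Let $Q$ be the blow-up of $\bar Z\times U$ along the diagonal copy of $Z$. Let $f':Q\to U$ be the projection and $E_Q$ the exceptional divisor, which is a $\bP^{e-1}$-bundle over $Z$. A point of $Q$ determines a subscheme of length two of $\bar U$. Let $Z'\subset Q$ be the locus where $\pi$ contracts this subscheme. Where $s_0\neq0$, it is defined by the $e$ equations $\delta(s_i/s_0)=0$. Here $t$ is a local equation of $E_Q$ and
$$\delta\psi(z,y)=(\psi(y)-\psi(z))/t.$$

Each point of $Q$ imposes $e$ conditions on $\pi$. So, for a fixed constructible set $A\subset Q$ and general $\pi$, we have $\dim(Z'\cap A)\leq\dim A-e$. In particular $Z'$ has no component in $E_Q$, and flat base change gives
$$\pi^*\pi_*[\bar Z]=[Z]+f'_*[Z']\quad\text{on }U.$$
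The left side is a multiple of a power of a very ample class. By Bertini's theorem that power is represented by a smooth subvariety transversal to $Y$. It remains to study $Z'$.

Put $\tilde Y=f'^{-1}(Y)$, and let $A\subset\tilde Y$ be the union of three sets:
\begin{itemize}
\item the points outside $E_Q$ above the singular locus of $\bar Z$; as $\bar Z$ is normal, this set has dimension $\leq e-1$;
\item the part of $E_Q$ above $B(f)$, of dimension $b+e-1$;
\item the points of $E_Q$ given by the tangent lines of the smooth curve $(Z\cap Y)\setminus B(f)$; this set has dimension $\leq1$.
\end{itemize}
Then $\dim(Z'\cap A)\leq b-1$. Along $\tilde Y\setminus A$, the variety $Q$ is smooth and $f'$ is transversal to $Y$. So $\tilde Y\setminus A$ is smooth of dimension $e+1$.

We check that the functions $\delta\psi$ span the $1$-jets of $\tilde Y$ at every point of $\tilde Y\setminus A$. Outside $E_Q$ this holds because the $1$-jets of $\psi$ at two distinct points can be prescribed. At a point of $E_Q$, choose local coordinates $x_1,\dots,x_e$ on $U$ such that the point is the direction $\partial/\partial x_1$ at the origin. The blow-up of the diagonal of $U\times U$ has local coordinates $z_1,\dots,z_e$, $t=y_1-z_1$ and $w_i=(y_i-z_i)/t$ for $i\geq2$. Modulo the square of the maximal ideal we have, for $i\geq2$,
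$$\delta x_1=1,\qquad\delta x_i=w_i,\qquad\delta(x_1x_i)=z_i,\qquad\delta(x_1^2)=2z_1+t.$$
The common kernel of the differentials of these functions is spanned by $\partial/\partial z_1-2\,\partial/\partial t$. The two projections of this vector to $U$ are $\pm\partial/\partial x_1$. So it is tangent to $\tilde Y$ only if $\partial/\partial x_1$ is tangent to both $Z$ and $Y$, and such points lie in $A$.

It follows that, at a point of $\tilde Y\setminus A$, the vanishing of the $e$ equations with dependent differentials is a condition of codimension $e+2$ on $\pi$. As $\tilde Y\setminus A$ has dimension $e+1$, this happens nowhere for general $\pi$. Hence, at all points of $Z'\cap\tilde Y$ outside $A$, the scheme $Z'$ is smooth and $Z'\to U$ is transversal to $Y$. This proves the claim.

We may therefore assume that $\gamma=f_*[Z]$ with $B(f)=\emptyset$. The scheme $\cC=Z\times_U(X\times S)$ is projective over $S$. By the Jacobian criterion it is smooth of relative dimension one along the fibres over $\Sigma$. After shrinking $S$, smoothness and transversality hold along all fibres. Comparing cycles on the strata as in step 1, we get $\varphi^*\gamma=\langle\cC\rangle$.

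\medskip
\emph{Step 3: reduction to connected curves through a fixed point.}
Let $X'=X\times\bP^r$ if $X$ is fibred over a curve, and $X'=X\times\bP^r\times\bP^1$ if $X$ is separably rationally connected. In both cases there is a morphism $h$ from $X'$ to a smooth curve, whose general fibre is smooth and separably rationally connected. For large $r$ we can embed $\cC$ in $X'\times S$ over $X\times S$.

Let $H\subset\operatorname{Hom}(\bP^1,X')$ be the open set of closed immersions which are very free curves in a smooth fibre of $h$. It is non empty, since the fibres have dimension $\geq3$ \cite[II.3.14, IV.3.9]{Kol}. These curves are free in $X'$, so $H$ is smooth and evaluation at $0$ is a smooth map $H\to X'$. Choose $t_0\in H(k)$ such that $x_0=t_0(0)$ lies on none of the curves $\cC_s$, $s\in\Sigma$. Replace $H$ by the component containing $t_0$, and shrink $S$ so that $x_0\times S$ is disjoint from $\cC$.

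Blow up $X'\times S$ along $\cC$ and $x_0\times S$, with exceptional divisors $E_1$ and $E_0$. The result is smooth and projective over $S$. For a sufficiently ample bundle $L$ on $X'$, the bundle $L(-E_1-E_0)$ is relatively very ample, and its sections on the fibres over $\Sigma$ lift. Choose $\dim X'-1$ sections which are general on these fibres. After shrinking $S$, their common zero scheme $\cC'$ is a family of smooth connected curves. It meets $E_0$ in a section and $E_1$ in a scheme finite over $S$. The fibres of $\cC'\to X'\times S$ are finite linear spaces, so this map is a closed immersion. Each curve $\cC'_s$ passes through $x_0$. For $s\in\Sigma$ its tangent direction there is general, so $h$ is generically \'etale on $\cC'_s$.

The same sections define a family $\cD\subset X'\times S$ of complete intersection curves. They generate the ideal of $\cC$ away from $\cC'$, so $[\cD]=[\cC]+[\cC']$ on every stratum. The family $\cD$ is pulled back from an open subset of the affine space $H^0(X',L)^{\dim X'-1}$. By (b), $\langle\cD\rangle$ is good. So it suffices to show that $\langle\cC'\rangle$ is good.

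\medskip
\emph{Step 4: attaching rational curves.}
The morphism $\cC'\times_{X'}H\to S$ is smooth, and it has the section $(x_0,t_0)$. Let $\cY$ be the union of the connected components of its fibres which meet this section. This is an open subscheme by \cite[15.6.5]{EGA}. Fix an integer $m\geq1$ with $m\geq h^1(\cC'_s,N_{\cC'_s/X'})$ for all $s\in\Sigma$. Let $\cY^m$ be the $m$-th fibre power of $\cY$ over $S$. It is smooth over $S$ with geometrically connected fibres, so the preimages of the strata of $S$ make it a stratified scheme. Since it has a section, $[T_n,M(\cY^m)]\to[T_n,M(S)]$ is onto.

A point of $\cY^m$ consists of a curve $C=\cC'_s$, points $p_1,\dots,p_m\in C$, and rational curves $t_j$ with $t_j(0)=p_j$. Consider the open set where the $t_j$ are pairwise disjoint and the scheme $t_j\cap C$ is the reduced point $p_j$. Over it, the unions $C^+=C\cup t_1\cup\dots\cup t_m$ form a flat family $\cC^+$ of nodal curves in $X'$. Let $\cG$ be the smaller open set where also $H^1(C^+,N_{C^+/X'})=0$.

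We show that $\cG$ meets the fibre over each $s\in\Sigma$. The map $\cY_s\to C$ is smooth, hence dominant. Let $p\in C$ be general. Then $h|_C$ is \'etale at $p$, so the normal space of $C$ at $p$ is identified with the tangent space of the fibre of $h$. The curves $t$ in $\cY_s$ through $p$ are very free in this fibre. Hence a general one has a general tangent direction at $p$, and avoids the other points of $C$ in the fibre. So we can choose the $t_j$ one after another, in distinct fibres of $h$, at general points and with general normal directions.

By \cite[Lemma 2.6]{GHS}, $N_{C^+/X'}|_C$ is the sheaf of rational sections of $N_{C/X'}$ with at most a simple pole at each $p_j$, in the direction of $t_j$. By Serre duality, allowing one more general pole lowers $h^1$ by one as long as $h^1$ is positive. Hence $H^1(C,N_{C^+/X'}|_C)=0$. On $t_j$, the bundle $N_{C^+/X'}$ contains the globally generated bundle $N_{t_j/X'}$ of the same rank, so $H^1(t_j,N_{C^+/X'}|_{t_j}(-p_j))=0$. Together these give $H^1(C^+,N_{C^+/X'})=0$.

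Thus $\cG$ meets every stratum of $\cY^m$. By Lemma \ref{open}, the map $[T_n,M(\cG)]\to[T_n,M(S)]$ is onto. Over $\cG$ we have
$$\langle\cC'\rangle=\langle\cC^+\rangle-\sum_j\langle t_j\rangle.$$
The family $\cC^+$ is pulled back from the smooth locus of the Hilbert scheme of $X'$. Each family $t_j$ is pulled back from the smooth variety $H$. By (b) the right side is good, and by (a) the class $\langle\cC'\rangle$ is good on $S$.
\end{proof}

\begin{rem}
We have no control over the variety $V$ in Theorem \ref{reduction}, so Theorem \ref{main} uses the full conjecture $(T_p)$ even for a single $X$. The argument says nothing about $\ell=p$, or about cycles defined over a given finite field. Whether $(T_p)$ implies the integral Tate conjecture for arbitrary fourfolds when $\ell$ is large is left open. For odd $\ell$, sections \ref{Motives} and \ref{Bundles} apply to every fourfold, but steps 3 and 4 above need rational curves.
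\end{rem}

\end{document}
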